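\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\rc}{\mathcal{R}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Rational Models of Closed Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $M$ a closed connected smooth manifold of any dimension, we construct a rational real algebraic set, possibly singular, which is bi-Lipschitz homeomorphic to $M$. This proves the singular form of Nash's rationality conjecture, which Benedetti and Marin established in dimension at most three. The tools include a version of Mikhalkin's blowup theorem with toric centers, and an elimination theorem for Lipschitz rational functions.
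\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected smooth $n$-manifold. By the theorem of Nash \cite{nash} and Tognoli \cite{tognoli}, $M$ is diffeomorphic to the real locus of a smooth projective variety. Nash conjectured that the variety can also be chosen birational to $\pp^n$. The three conditions (smooth, projective, rational) are incompatible in general, as was shown by Comessatti \cite{comessatti} for $n=2$, by Koll\'ar \cite{kollar-nash} for $n=3$, and by Viterbo and Eliashberg for all $n\geq3$ (see \cite{mangolte}). This leaves the question of whether rationality can be achieved at the expense of one of the other two conditions.

For $n\leq3$ it can. Benedetti and Marin \cite{BM} constructed singular projective rational models, and Koll\'ar \cite{kollar-nonproj} constructed smooth non-projective ones for $n=3$. In higher dimensions the available general result is topological: Mikhalkin \cite{mikhalkin}, extending \cite{AK-rational,BM}, proved that $M$ is obtained from $\rr\pp^n$ by differentiable blowups and blowdowns. We refer to \cite{mangolte} for a survey.

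We will show that \emph{if singularities are allowed, Nash's conjecture holds in every dimension}. To state this, we equip Lipschitz maps with the \emph{Lipschitz norm}, the sum of the supremum norm and the Lipschitz constant.

\begin{defn}
A real algebraic set $X\subset\rr^k$ is \emph{rational} if it is irreducible and its field of rational functions is purely transcendental over $\rr$.
\end{defn}

Section \ref{sec:proof} proves the following.

\begin{thm}\label{thm:main}
Let $M$ be a closed connected smooth manifold of dimension $n\geq1$. Then $M$ is bi-Lipschitz homeomorphic to a rational real algebraic set $X$. The set $X$ is biregular to the real locus of an integral projective variety birational over $\rr$ to $\pp^n$.

Moreover, given a smooth embedding $\iota:M\to\rr^k$ and $\epsilon>0$, we can take $X\subset\rr^{k+l}$ for some $l$, with the homeomorphism $M\to X$ within $\epsilon$ of $(\iota,0)$ in the Lipschitz norm.
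\end{thm}

\begin{example}
A closed hyperbolic manifold of dimension $n\geq3$ is never a real component of a smooth projective uniruled variety, by the theorem of Viterbo and Eliashberg. By Theorem \ref{thm:main} it is homeomorphic to the whole real locus of a singular rational one.
\end{example}

The theorem gives no description of the singularities of $X$, and we do not address the smooth non-projective form of the conjecture.

The construction follows a chain
\begin{equation}\label{eq:chain}
\rr\pp^n=N_0\dashrightarrow N_1\dashrightarrow\cdots\dashrightarrow N_r=M
\end{equation}
of blowups and blowdowns. On each $N_i$ we construct a sequence of rational models in which all smooth functions, line bundles and bordism classes are limits of algebraic ones. We call this a \emph{rational structure}. There are two difficulties in passing from one $N_i$ to the next.

The first is that Mikhalkin's centers are arbitrary manifolds. To blow down we need an algebraic map onto the center, and maps to a general variety cannot be approximated algebraically. We therefore show that the centers in \eqref{eq:chain} can be taken to be real toric manifolds, embedded in a special way.

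The second is that a center has to be given equations. A cobordism argument in the style of Tognoli represents it as the injective image of an algebraic set. However, the Zariski closure of such an image has extra real points, which come from pairs of conjugate points. For instance, the closure of the curve $s\mapsto(s^2+1,s^3+s)$ contains the origin, the image of $s=\pm i$. In higher dimensions the extra points may run through the center itself. When the ambient space is $\rr^n$ they can be moved away, by methods of Akbulut and King \cite{AK-approx} and Banecki \cite{banecki}. Our ambient spaces are singular, and we leave the extra points where they are. Because their preimages come in pairs, a parity argument produces a continuous rational function comparable to a power of the distance to the center. From it we obtain Lipschitz rational equations, and these suffice for blowing up.

Section \ref{sec:functions} contains the results on functions, and does not depend on the rest of the proof. Continuous rational functions were introduced into real algebraic geometry by Kucharz \cite{kucharz}, and developed in \cite{KN,FHMM}. The parity argument rests on work of Coste and Kurdyka \cite{CK}, McCrory and Parusi\'nski \cite{MP}, and Parusi\'nski and Szafraniec \cite{PS}.

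\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Homology and cohomology have coefficients in $\zz/2$. Functions \emph{converge} if they do so in the Lipschitz norm. Statements about a sequence indexed by $j$ are meant for large $j$. Piecewise regular functions and convergence of submanifolds are defined in \S\ref{sub:piecewise} and \S\ref{sub:perturb}.

\subsection{Blowups with toric centers}

For a closed submanifold $B\subset N$, let $\nu_B$ be its normal bundle and $\Bl_BN$ the blowup. Let $E_B=\pp(\nu_B)$ be the exceptional hypersurface and $\oo(E_B)$ its line bundle. If $B$ is connected of codimension at least two, then
\[
H^1(\Bl_BN)=H^1(N)\oplus\langle[E_B]\rangle,
\]
and $H^1(N)$ consists of the classes that vanish on the fibers of $E_B\to B$. In particular, $H^1(N)\to H^1(B)$ is onto if and only if $H^1(\Bl_BN)\to H^1(E_B)$ is onto.

\begin{thm}[Mikhalkin \cite{mikhalkin}]\label{thm:mikhalkin}
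Every closed connected smooth $n$-manifold is obtained from $\rr\pp^n$ by finitely many blowups and blowdowns along closed smooth submanifolds.
\end{thm}

By a \emph{toric manifold} we mean the real locus of a smooth projective toric variety with split torus. Its cohomology ring is generated by the classes of the invariant hypersurfaces \cite{DJ}, so each of its line bundles is isomorphic to an invariant algebraic one. The projectivization of a sum of line bundles over a toric manifold is thus again a toric manifold.

\begin{defn}
A closed connected submanifold $B\subset N$ of codimension at least two is \emph{split} if $\nu_B$ is a sum of line bundles and $H^1(N)\to H^1(B)$ is onto. It is \emph{standard} if it is also diffeomorphic to a toric manifold. We write $N\approx N'$ if $N$ and $N'$ are related by blowups and blowdowns along standard centers.
\end{defn}

A \emph{toric chart} is an open subset of $N$ identified with the real locus of a smooth quasi-projective toric variety, such that the classes of its invariant hypersurfaces extend to $H^1(N)$. A tubular neighborhood of a standard submanifold is a toric chart. Conversely, a compact orbit closure of codimension at least two in a toric chart is standard. If we blow up a submanifold that meets a toric chart in an orbit closure, the preimage of the chart is a toric chart.

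\begin{prop}\label{prop:toric}
Every closed connected smooth $n$-manifold satisfies $M\approx\rr\pp^n$.
\end{prop}

\begin{proof}
We use induction on $n$, the cases $n\leq1$ being trivial. Call a center $B\subset N$ \emph{harmless} if $\Bl_BN\approx N$. By Theorem \ref{thm:mikhalkin} it is enough to show that all connected centers of codimension at least two are harmless. For a submanifold $Z\subset B$, put $\widetilde B=\Bl_ZB$ and $P=\pp(\nu_B|_Z)$. We have the usual identifications
\begin{equation}\label{eq:nested}
\Bl_{\widetilde B}\Bl_ZN=\Bl_P\Bl_BN,\qquad
\nu_{\widetilde B}=\nu_B\otimes\oo(E_Z),\qquad
\nu_P=\oo(-1)\oplus\nu_{Z/B}.
\end{equation}

\emph{Step 1: split centers are harmless.} Write $(N,B)\approx(N',B')$ if $B$ and $B'$ are split, $N\approx N'$ and $\Bl_BN\approx\Bl_{B'}N'$. By induction $B\approx\rr\pp^{\dim B}$, and a split copy of a projective space is standard. So it suffices to extend each standard blowup or blowdown of $B$ to an equivalence of pairs.

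Let $Z\subset B$ be standard in $B$, or a toric hypersurface with $H^1(B)\to H^1(Z)$ onto. Then $Z\subset N$ and $P\subset\Bl_BN$ are standard and $\widetilde B$ is split. By \eqref{eq:nested},
\begin{equation}\label{eq:pairs}
(N,B)\approx(\Bl_ZN,\widetilde B).
\end{equation}
This takes care of blowups.

Now let $B=\Bl_ZB'$ with $Z$ standard in $B'$. Put $\alpha=\nu_{Z/B'}$ and let $D=\pp(\alpha)\subset B$ be the exceptional hypersurface, with normal line bundle $\tau$. Then $D$ is standard in $N$. Choose a toric chart around $D$ in which $B$ is an orbit closure, compatibly with the splitting of $\nu_B$. Call a summand of $\nu_B$ \emph{odd} if it is nontrivial on the fibers of $D\to Z$, and \emph{even} otherwise. We first arrange that all summands are odd.

Applying \eqref{eq:pairs} to $D$ leaves $B$ unchanged and reverses all parities. This suffices if all summands are even. Otherwise, suppose $\nu_B=\nu'\oplus\nu''$ with $\nu'\neq0$ even and $\nu''\neq0$ odd. Blow up $D$, and call the result $N$ again. The exceptional hypersurface contains the standard submanifold $Y=\pp(\tau\oplus\nu')$, which meets $B$ along $D=\pp(\tau)$. There are toric normal coordinates $(t,u,v)$ along $D$ with
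\[
B=\{u=v=0\},\qquad Y=\{t=v=0\},
\]
where $u$ corresponds to the odd bundle $\nu'\otimes\tau$ and $v$ to the even bundle $\nu''\otimes\tau$. Blowing up $Y$ replaces $v$ by $v/t$. So $B$ is split in $\Bl_YN$, with all summands odd.

We check that $\Bl_BN\approx\Bl_B\Bl_YN$. Over $D$, the blowups are star subdivisions of an orthant. Let $T$ be the basis vector corresponding to $t$, and let $U$ and $V$ be the sums of the basis vectors corresponding to $u$ and $v$. Put $b=U+V$, $y=T+V$ and $r=T+U+V$. Subdividing successively at $y$, $b$ and $r=U+y$ gives the same fan as subdividing at $b$, $y$ and $r=T+b$. Indeed, in the span of $T,U,V$ both fans have the maximal cones
\[
\langle T,U,r\rangle,\quad\langle U,b,r\rangle,\quad\langle b,y,r\rangle,\quad\langle y,T,r\rangle,\quad\langle b,y,V\rangle .
\]
At each stage the full fan is recovered from this section by the same rule: replace $U$ by all basis vectors of $u$ if $U$ is a generator of the cone, adjoin all but one of them if it is not, and treat $V$ likewise. Thus one blowup of $\Bl_B\Bl_YN$ agrees with the result of two blowups of $\Bl_BN$. All three centers lie over $Y$. They are compact orbit closures in toric charts, hence standard.

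We may now assume that all summands are odd. A neighborhood of $D$ is then the total space of $\tau\otimes(\rr\oplus\nu_0)$, with $\nu_0$ a sum of line bundles on $Z$, and $B$ is given by the summand $\rr$. The exceptional hypersurface of $\Bl_DN$ is $\pp(\alpha)\times_Z\pp(\rr\oplus\nu_0)$, and it can be contracted along the first factor. This gives
\[
\Bl_DN=\Bl_{D'}N',\qquad D'=\pp(\rr\oplus\nu_0),\qquad\nu_{D'}=\oo(-1)\otimes\alpha .
\]
The center $D'$ is standard. The image of $B$ in $N'$ is a copy of $B'$, which meets $D'$ transversally in the section $\pp(\rr)$ and is an orbit closure in the chart around $D'$.

The pullback of $\nu_{B'}$ to $B$ is $\nu_B\otimes\oo(E_D)$. Near $D$ its splitting is pulled back from that of $\nu_0$, so the splitting descends to $B'$. A class in $H^1(B')$ pulls back to $B$ and extends to $\Bl_DN$. The extension vanishes on the contracted fibers, so it descends to $N'$. Hence $B'$ is split. Finally, \eqref{eq:pairs} and transversality give
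\[
\Bl_BN\approx\Bl_B\Bl_DN=\Bl_{\widetilde D'}\Bl_{B'}N'\approx\Bl_{B'}N',
\]
where the proper transform $\widetilde D'$ is a compact orbit closure in a toric chart. This completes Step 1.

\emph{Step 2: all centers are harmless.} Consider a connected center $B$ together with a submersion $B\to Y$ onto a closed manifold and a bundle $\xi$ of rank $r\geq1$ on $Y$, such that
\begin{itemize}
\item the fibers $F$ are connected and $H^1(N)\to H^1(F)$ is onto;
\item $\nu_B$ is a sum of line bundles and of bundles $L\otimes\xi$, with $L$ a line bundle on $B$.
\end{itemize}
Every center has such data, with $Y=B$ and $\xi=\nu_B$. Let $h$ be the codimension of the image of $H^1(N)$ in $H^1(B)$. We use lexicographic induction on $(\dim Y,r,h)$. If $r=1$ and $h=0$, then $B$ is split and Step 1 applies. Otherwise we choose $Y_0\subset Y$ as follows.

If $r\geq2$, let $Y_0$ be the zero set of a transverse section of $\xi$. If $r=1$ and $h>0$, the exact sequence $H^1(Y)\to H^1(B)\to H^1(F)$ provides a class on $Y$ whose pullback does not extend to $N$. In this case let $Y_0$ be a hypersurface dual to that class.

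Apply \eqref{eq:nested} to the preimage $Z\subset B$ of $Y_0$. The components of $Z$ and $P$ carry data as above over the components of $Y_0$. Here $H^1$ of a fiber of $P$ is generated by $H^1(F)$ and $[E_B]$. Since $\dim Y_0<\dim Y$, both $Z$ and $P$ are harmless.

The center $\widetilde B$ fibers over $\Bl_{Y_0}Y$ with fiber $F$. In the first case $\xi$ splits off a line bundle there, even if $Y_0$ is empty, so $r$ drops. In the second case $\widetilde B=B$ and the chosen class extends as $[E_Z]$, so $h$ drops. Thus $\widetilde B$ is harmless, and by \eqref{eq:nested} so is $B$.
\end{proof}

\subsection{Models and lifts}

Let $N$ be a closed connected $n$-manifold.

\begin{defn}
A \emph{model} of $N$ is a bi-Lipschitz homeomorphism $\phi:N\to C$ onto a constructible set $C\subset\rr^k$ with the following property. After removing constructible subsets of dimension less than $n$ from $C$ and from $\rr^n$, there is a bijection between them which is piecewise regular in both directions. The \emph{ring} $\rc$ of the model consists of the Lipschitz functions on $N$ which are piecewise regular on $C$.
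\end{defn}

Appending finitely many elements of $\rc$ to $\phi$ gives a model with the same ring. By the Weierstrass theorem, a smooth function of finitely many elements of $\rc$ lies in the closure $\overline\rc$ for the Lipschitz norm.

Fix a sequence of models $\phi_j:N\to C_j$ with rings $\rc_j$. A \emph{lift} of a function $f$ is a sequence $f_j\in\rc_j$ converging to $f$. The functions that have lifts form a closed algebra, stable under composition with smooth functions. We regard projective spaces and Grassmannians as algebraic sets of orthogonal projectors, and consider two conditions.
\begin{itemize}
\item[(S1)] Every smooth function on $N$ has a lift.
\item[(S2)] Every smooth map $N\to\rr\pp^l$ has a lift with values in $\rr\pp^l$.
\end{itemize}
Condition (S1) holds as soon as one smooth embedding of $N$ has a lift. For a matrix $A$ and a rank one projector $\Pi$ with $A\Pi\neq0$, write
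\[
A\cdot\Pi=A\Pi A^T/\tr(A\Pi A^T)
\]
for the projector onto the image of $A\Pi$. Two maps classifying the same line bundle are related by such an operation with $A$ smooth. So, given (S1), it is enough to check (S2) for one classifying map of each line bundle. Taking tensor products of projectors, we may restrict to a basis of $H^1(N)$.

If $k_j:N\to N$ converge to the identity, we can replace $\phi_j$ by $\phi_j\circ k_j^{-1}$, and each $f_j\in\rc_j$ by $f_j\circ k_j^{-1}$. We call this \emph{reparametrizing} by $k_j$. By \S\ref{sub:perturb} it preserves lifts of smooth maps, the identities between them, and the realizations defined next.

\subsection{Realizable cycles}

In this subsection we assume (S1). Let $y$ be the coordinates on $\rr^m$.

\begin{defn}
A \emph{realization} of a compact submanifold $Z\subset N\times\rr^m$ without boundary is a sequence of subsets $Z_j$ such that
\begin{itemize}
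\item[(R1)] $Z_j$ is the zero set of some $u_j\in\rc_j[y]$;
\item[(R2)] $Z_j$ converges to $Z$;
\item[(R3)] on any given compact set, every smooth function vanishing on $Z$ is a limit of elements of $\rc_j[y]$ vanishing on $Z_j$.
\end{itemize}
A smooth map $f:Z\to N$ from a closed manifold is \emph{realizable} if it is the first component of an embedding $Z\subset N\times\rr^m$ which has a realization with the following extra datum. There are matrices $\Pi_j$ over $\rc_j[y]$, converging near $Z$ to a smooth matrix $\Pi$, which are projectors of fixed rank along $Z_j$, and $\im\Pi|_Z$ represents the stable normal bundle $f^*TN-TZ$.
\end{defn}

\begin{lem}\label{lem:criterion}
Suppose $Z_j$ satisfies (R1) and (R2). Suppose $\sigma_j\in\rc_j[y]^r$ vanishes on $Z_j$ and converges near $Z$ to a smooth map $\sigma$ whose components generate the ideal of $Z$ near $Z$. Then (R3) holds.
\end{lem}

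\begin{proof}
Write a smooth function vanishing on $Z$ as $\langle a,\sigma\rangle+b$, where $a$ is supported close to $Z$ and $b$ vanishes near $Z$. Let $\iota$ be an embedding of $N$ with lift $\iota_j$. Using a tubular neighborhood, write $a=A(\iota,y)$ and $b=B(\iota,y)$ with $A,B$ smooth and constant in the normal directions near $\iota(N)$. On a compact set $K$, the functions
\[
\langle A(\iota_j,y),\sigma_j\rangle+B(\iota_j,y)
\]
converge to the given one. The last term vanishes near $Z_j$, so on $K$ it equals $u_j$ times a smooth function of $(\iota_j,y,u_j)$. For each $j$, approximate this smooth function and $A$ closely enough by polynomials.
\end{proof}

Let $\mathfrak N_*(N)$ be the unoriented bordism of $N$. The next lemma adapts the argument by which Tognoli \cite{tognoli} and Akbulut and King \cite{AK-book} cut a manifold out of a cobordism.

\begin{lem}\label{lem:moving}
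(a) A map bordant to a realizable map is realizable.

(b) The realizable classes form an $\mathfrak N_*$-submodule of $\mathfrak N_*(N)$. If (S2) holds, their fundamental classes in $H_*(N)$ are closed under cap product with $H^1(N)$.

(c) If the fundamental classes of realizable maps span $H_*(N)$, then every map from a closed manifold to $N$ is realizable.
\end{lem}

\begin{proof}
We prove (a). Let $V\to N$ be a bordism from a realizable $Z$ to $Z'$. Replacing $Z_j$ by the graph of $\Pi_j$, we may assume $Z_j\subset N\times\rr^m\times G$, where $G$ is a Grassmannian whose tautological bundle $\gamma$ restricts to the stable normal bundle of $Z$. After enlarging $G$, the map $Z\to G$ extends to a map classifying the stable normal bundle of $V\to N$. After enlarging $m$, we obtain an embedding
\[
V\subset A=N\times\rr^m\times G\times\rr
\]
which extends $Z\times\{0\}$, and whose last coordinate $t$ vanishes exactly on $Z$. For $m$ large, the normal bundle of $V$ is isomorphic to the pullback $\xi$ of the sum of $\gamma$, $TG$ and a trivial bundle. Note that $\xi$ is the image of a projector with polynomial entries.

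Attach open collars to $V$ in $A$. Choose a smooth section $\sigma$ of $\xi$ which cuts out the resulting manifold $V^+$ transversally in a neighborhood $O$ of $V$. Choose a smooth function $g$, equal to $1$ outside a compact subset of $O$, whose restriction to $V^+$ is negative in the interior of $V$, positive on the collars, and vanishes transversally on $\partial V$. Then $(\sigma,g)$ is transverse to zero, with zero set $Z\sqcup Z'$.

From now on $y$ denotes all Euclidean coordinates on $A$, and $Z_j$ stands for $Z_j\times\{0\}$. Choose $\rho$ such that $g=1$ for $|y|\geq\rho$. By (R3) there are $\sigma_j$ and $g_j$ with entries in $\rc_j[y]$, vanishing on $Z_j$ and converging to $\sigma$ and $g$ for $|y|\leq3\rho$. Applying the projector, we may assume $\sigma_j$ is a section of $\xi$. Add to $g_j$ the term
\[
u_j^2\,(|y|/2\rho)^{2a_j},
\]
where $u_j$ has zero set $Z_j$. Being continuous and semialgebraic, $u_j^2$ is bounded below by a power of $|y|$ for $|y|\geq\rho$. So for $a_j$ large, the new $g_j$ is positive for $|y|\geq\rho$ and still converges to $g$ for $|y|\leq\rho$.

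The zero set of $(\sigma_j,g_j)$ in $A$ now converges to $Z\sqcup Z'$. The part near $Z$ contains $Z_j$, and hence equals $Z_j$ by invariance of domain. Introduce a new coordinate $w$ and the equation $wt=1$. This removes $Z_j$ and replaces the other part by the graph of $1/t$. By Lemma \ref{lem:criterion} the result is a realization of $Z'$, and the coordinate in $G$ supplies the projector.

We prove (b), using Lemma \ref{lem:criterion} to check (R3) each time. For a disjoint union, place the two realizations at different heights in a new coordinate, after stabilizing the projectors to have the same size and rank. For the product with a closed manifold, take a nonsingular algebraic model of it \cite{tognoli}, embedded as the graph of its Gauss map. For a line bundle $L$, choose a section $\ell$ whose pullback to $Z$ is transverse. Let $\Pi^L_j$ be a lift of its projector as in (S2), and $\ell_j$ a lift of $\ell$. Add the equations $\Pi^L_j\ell_j=0$ and replace $\Pi_j$ by $\Pi_j\oplus\Pi_j^L$. This realizes the cap product with $w_1(L)$.

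Part (c) follows, since bordism classes whose fundamental classes span $H_*(N)$ generate $\mathfrak N_*(N)$ as an $\mathfrak N_*$-module \cite[\S17]{CF}.
\end{proof}

\begin{defn}
A \emph{rational structure} on $N$ is a sequence of models satisfying (S1), (S2) and
\begin{itemize}
\item[(S3)] every smooth map from a closed manifold to $N$ is realizable.
\end{itemize}
\end{defn}

The constant sequence given by the standard algebraic model is a rational structure on $\rr\pp^n$. Indeed, (S1) and (S2) are clear. The identity map is realizable, and $H^*(\rr\pp^n)$ is generated by $H^1$, so (S3) follows from Lemma \ref{lem:moving}.

\subsection{Equations for a submanifold}

\begin{prop}\label{prop:equations}
Let $N$ have a rational structure and let $W\subset N$ be a closed submanifold. There are subsets $W_j$ converging to $W$ such that every smooth function vanishing on $W$ has a lift vanishing on $W_j$.
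\end{prop}

\begin{proof}
By (S3) there is a smooth map $\eta:N\to\rr^m$ whose graph $Z$ over $W$ has a realization $Z_j$. Let $W_j$ be the projection of $Z_j$ to $N$. It converges to $W$.

Let $f$ vanish on $W$, and let $K$ be a closed ball containing $\eta(N)$ in its interior. By (R3) there are $q_j\in\rc_j[y]^m$ and $F_j\in\rc_j[y]$ which vanish on $Z_j$ and converge on $N\times K$ to $y-\eta(x)$ and $f(x)$ respectively. For each $x$ the map $q_j(x,\cdot)$ has exactly one zero $\eta_j(x)$ in $K$. This zero is simple, and $\eta_j\to\eta$. Hence $Z_j$ is the graph of $\eta_j$ over $W_j$, and the functions $F_j(x,\eta_j(x))$ converge to $f$. By Proposition \ref{prop:elimination} below, each of them is within $1/j$ of an element of $\rc_j$ vanishing on $W_j$.
\end{proof}

\subsection{Blowing up}

\begin{prop}\label{prop:up}
If $N$ has a rational structure and $W\subset N$ is standard, then $\widetilde N=\Bl_WN$ has a rational structure.
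\end{prop}

\begin{proof}
Let $\pi:\widetilde N\to N$ be the projection and $E$ the exceptional hypersurface. Since $W$ is split, $\nu_W$ is the restriction of a sum $\xi$ of line bundles on $N$. Represent $\xi$ by a projector $\Xi$ which is constant along the fibers of a tubular neighborhood of $W$. By (S2), $\Xi$ has a lift $\Xi_j$ consisting of projectors.

Let $s$ be a section of $\xi$ which equals the fiber coordinate near $W$. Let $\chi$ be a smooth function which vanishes near $W$ and is nonzero at the other zeros of $s$. By Proposition \ref{prop:equations} there are lifts $s_j$ and $\chi_j$ vanishing on $W_j$. We may assume $s_j=\Xi_js_j$.

Near $W$, let $k_j(x)$ be the point in the same fiber as $x$ with fiber coordinate $\Xi s_j(x)$. These maps converge to the identity. Extend them to $N$ by a cutoff and reparametrize. Then $\Xi s_j=s$ near $W$. Hence $s_j=A_js$ near $W$, where $A_j:\im\Xi\to\im\Xi_j$ is inverse to the projection $\Xi$, and $A_j$ converges to the identity of $\xi$. In particular $W_j\subset W$, so $W_j=W$ by invariance of domain. The vector $(s_j,\chi_j^2)$ therefore vanishes exactly on $W$, and $\phi_j(W)$ is constructible.

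On $N\setminus W$ let $\Pi_j$ and $\Pi$ be the projectors onto the lines spanned by $(s_j,\chi_j^2)$ and $(s,\chi^2)$. The map $\Pi$ extends smoothly to $\widetilde N$, where it classifies $\oo(E)$, and $(\pi,\Pi)$ is an embedding. Locally near $E$ we have $s=t\theta$, with $t$ an equation for $E$ and $\theta$ a smooth unit vector. The image of $\Pi_j$ is spanned by
\[
(A_j\theta,\ \chi_j^2/t).
\]
Near $W$ the functions $\chi_j$ converge to zero, and they vanish on $W$. So $\chi_j^2/t$ extends by zero over $E$ and converges to zero. Thus $\Pi_j$ extends to $\widetilde N$ and converges to $\Pi$.

It follows that $(\phi_j\circ\pi,\Pi_j)$ is a bi-Lipschitz embedding. Its image is the union of a piecewise regular graph over $C_j\setminus\phi_j(W)$ and the bundle of projective spaces $\pp(\im\Xi_j)$ over $\phi_j(W)$. So it is a model of $\widetilde N$, and its ring contains $\pi^*\rc_j$ and the entries of $\Pi_j$. This gives (S1) and (S2).

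The ring $H^*(W)$ is generated by $H^1(W)$, so $H^*(N)\to H^*(W)$ is onto. Consequently $H^*(\widetilde N)$ is generated by $\pi^*H^*(N)$ and $[E]$. By Thom's theorem, any class in $H^*(N)$ is dual to a map $Z\to N$, which we may take transverse to $W$. A realization of this map pulls back to a realization of $Z\times_N\widetilde N\to\widetilde N$, by \S\ref{sub:perturb} and Lemma \ref{lem:criterion}. Now (S3) follows from Lemma \ref{lem:moving}.
\end{proof}

\subsection{Blowing down}

\begin{prop}\label{prop:down}
If $B\subset N$ is standard and $\widetilde N=\Bl_BN$ has a rational structure, then $N$ has a rational structure.
\end{prop}

\begin{proof}
Let $\phi_j$ and $\rc_j$ be the models and rings of $\widetilde N$, and let $E$ be the exceptional hypersurface. We regard functions on $N$ as functions on $\widetilde N$. Identify $B$ with a toric manifold, embedded as an algebraic set in a Euclidean space. Let $\beta$ be the map to $B$ defined near $E$ by a tubular neighborhood of $B$.

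Embed $\nu_B$ in a trivial bundle, and choose a smooth map $e:N\to\rr^p$ which equals the fiber coordinate near $B$ and vanishes only on $B$. The projector $\Pi$ onto the line spanned by $e$ extends smoothly to $\widetilde N$. A neighborhood of $E$ consists of pairs $(z,v)$ with $z\in E$ and $v\in\im\Pi(z)$, and there $e=v$. Choose a lift $\Pi_j$ as in (S2), and a lift $e_j$ with $e_j=\Pi_je_j$.

\emph{Making $\beta$ algebraic.} By Cox's construction \cite{cox}, $B$ is the quotient of a Zariski open subset of a vector space by a free action of $(\rr^*)^\rho$. So a map to $B$ is given by $\rho$ line bundles and by sections of prescribed tensor products of them, subject only to an open condition. The line bundles for $\beta$ extend to $\widetilde N$, because $B$ is split.

Let $Y$ be the algebraic set of tuples consisting of $\rho$ rank one projectors and vectors in the prescribed tensor products of their images. We obtain a smooth map $g:\widetilde N\to Y$, and a regular map $\Gamma$ from a Zariski open set $Y^\circ\supset g(E)$ to $B$, with $\beta=\Gamma\circ g$ near $E$. By (S1) and (S2), $g$ has a lift $g_j$ with values in $Y$. Put $\beta_j=\Gamma\circ g_j$ near $E$.

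Since $E\to B$ is a submersion, there is a smooth map $H(z,b)\in E$, defined for $b$ near $\beta(z)$, with $\beta(H(z,b))=b$ and $H(z,\beta(z))=z$. The maps
\[
k_j(z,v)=\bigl(z',\Pi(z')e_j(z,v)\bigr),\qquad z'=H(z,\beta_j(z,v)),
\]
converge to the identity. Extend them by a cutoff and reparametrize. Then $\beta_j=\beta$ and $\Pi e_j=e$ near $E$, so that
\[
e_j=\Pi_je/\tr(\Pi\Pi_j)\quad\text{near }E.
\]
In particular $d_j=|e_j|^2\in\rc_j$ vanishes exactly on $E$.

\emph{The models of $N$.} Call a convergent sequence $f_j\in\rc_j$ \emph{descending} if near $E$
\[
f_j=G(\beta)+\langle e,a_j\rangle,
\]
where $G$ is a regular function on $B$ and $a_j$ converges on a neighborhood of $E$ in $\widetilde N$. Such a sequence consists of functions on $N$, and converges in the Lipschitz norm of $N$. Indeed, at distance $r$ from $B$ we have $|e|\leq cr$, while the gradient of a function measured on $N$ is at most $c/r$ times its gradient measured on $\widetilde N$. For the same reason $d_j\rc_j$ consists of Lipschitz functions on $N$. Regular functions of descending sequences are descending.

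Write $\Gamma=P/Q$ with $P,Q$ polynomial, $Q\geq0$ on $Y$ and $Q>0$ on $Y^\circ$. Then
\[
b_j=P(g_j)/(Q(g_j)+d_j)
\]
is descending, equals $\beta$ on $E$, and converges to a smooth map $b$ on $\widetilde N$. Let $f$ be a smooth function on $N$ whose restriction to $B$ is regular, and extend this restriction to a regular function $G$ on the Euclidean space. Then $f-G(b)$ vanishes on $E$, so it equals $\langle e,a\rangle$ with $a$ smooth on $\widetilde N$. If $a_j$ lifts $a$, then $G(b_j)+\langle e_j,a_j\rangle$ is a descending lift of $f$.

Choose a smooth embedding $\iota$ of $N$ which is regular on $B$, and a descending lift $\iota_j$. Then
\[
\phi_j'=(\iota_j,\ b_j,\ d_j,\ d_j\phi_j)
\]
is a bi-Lipschitz embedding of $N$. Off $B$ we recover $\phi_j$ by dividing by $d_j$, so $\phi'_j(N\setminus B)$ is constructible and is in piecewise regular bijection with $C_j\setminus\phi_j(E)$. The set $\phi_j'(B)$ is a regular graph over $B$. Thus $\phi_j'$ is a model of $N$. Its ring $\rc_j'$ consists of the Lipschitz functions on $N$ which are piecewise regular on $C_j\setminus\phi_j(E)$ and on $B$. It contains $d_j\rc_j$ and the terms of all descending sequences.

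\emph{The three conditions.} Condition (S1) holds because $\iota$ has a lift.

For (S2), recall that line bundles on $B$ are algebraic. So a line bundle on $N$ is classified by a map $\Lambda$ which is regular on $B$. Let $A_j$ be a descending lift of $\Lambda$, and let $\Lambda_j$ be a lift of $\Lambda$ on $\widetilde N$ consisting of rank one projectors. The projectors $A_j\cdot\Lambda_j$ converge to $\Lambda$. Near $E$ we have $\Lambda(\beta)\cdot\Lambda_j=\Lambda(\beta)$, and $A_j-\Lambda(\beta)$ has entries of the form $\langle e,a_j\rangle$. Hence $A_j\cdot\Lambda_j$ is descending.

For (S3), note that $H^*(B)$ is generated by restrictions from $H^1(N)$. So every class in $H^*(N)$ is the sum of a polynomial in $H^1(N)$ and a class that comes from $H^*(N,B)\cong H_{n-*}(N\setminus B)$. By Lemma \ref{lem:moving} and Thom's theorem it suffices to realize maps $Z\to N\setminus B$.

Realize such a map in $\widetilde N$. Let $u_j$ be as in (R1), let $\sigma_j$ be given by (R3) for generators of the ideal of $Z$, and let $\Pi^Z_j$ be the projector. The graph of $w=1/d_j$ over $Z_j$ is the zero set of
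\[
(d_ju_j)^2+(wd_j-1)^2\in\rc_j'[y,w].
\]
Lemma \ref{lem:criterion} applies to $(d_j\sigma_j,wd_j-1)$, and $wd_j\Pi^Z_j$ serves as the projector.
\end{proof}

\subsection{Conclusion}

By Propositions \ref{prop:toric}, \ref{prop:up} and \ref{prop:down}, $M$ has a rational structure. Choose a lift of $\iota$ and a term $\iota_j$ within $\epsilon/2$ of $\iota$. By Lemma \ref{lem:algebraic} below there is a tuple $h$ of elements of $\rc_j$ such that the image of $(\iota_j,\phi_j,h)$ is an algebraic set. Scale $\phi_j$ and $h$ down until this map is within $\epsilon$ of $(\iota,0)$, and let $X$ be its image.

The map is a model of $M$. So there is a regular map from a Zariski open subset of $\rr^n$ to $X$, with a piecewise regular inverse, whose image has complement of dimension less than $n$. Since $X$ is a topological $n$-manifold, this image is dense. Hence $X$ is irreducible and birational to $\rr^n$.

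Finally, by \eqref{eq:sphere} below, $X$ is biregular to an algebraic subset of a sphere. The projective closure of that subset has no real points at infinity. Theorem \ref{thm:main} follows.

\section{Lipschitz Rational Functions}\label{sec:functions}

We use the terminology of \cite{BCR}. The notation $a\lesssim b$ means $a\leq cb$ for a constant $c$, and $a\asymp b$ means $a\lesssim b\lesssim a$.

\subsection{Piecewise regular functions}\label{sub:piecewise}

A subset of $\rr^k$ is \emph{constructible} if it is a finite union of Zariski locally closed sets. A function on a constructible set is \emph{piecewise regular} if it is regular on each member of a finite partition into such sets. No continuity is required. Piecewise regular maps are closed under composition, and their graphs and zero sets are constructible.

Let $S$ be Zariski locally closed. A strictly positive regular function on $S$ is a sum of squares of regular functions. Indeed, the Positivstellensatz \cite[\S4.4]{BCR} gives $fs=1+s'$ with $s,s'$ sums of squares, and then $f=s(1+s')/s^2$. In particular, if $y$ is a bounded regular map on $S$, there are a constant $c>0$ and a regular map $w$ such that
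\begin{equation}\label{eq:sphere}
|y|^2+|w|^2=c\quad\text{on }S.
\end{equation}

The following is a local form of a result of Koll\'ar and Nowak \cite{KN}.

\begin{lem}\label{lem:hereditary}
Let $f$ be a continuous function on an open set $U\subset\rr^k$ which agrees with a rational function $P/Q$ wherever $Q\neq0$. Then $f$ is the restriction of a piecewise regular function on $\rr^k$.
\end{lem}

\begin{proof}
Choose a vector $v$ at which the top degree part of $Q$ is nonzero. Expand $P(x+sv)=\sum P_i(x)s^i$ and $Q(x+sv)=\sum Q_i(x)s^i$. If $i$ is least with $Q_i(x)\neq0$, then letting $s\to0$ gives $f(x)=P_i(x)/Q_i(x)$.
\end{proof}

\begin{lem}\label{lem:algebraic}
Let $C\subset\rr^k$ be compact and constructible. There is a Lipschitz piecewise regular map $h:C\to\rr^l$ whose graph is an algebraic set.
\end{lem}

\begin{proof}
We show that for every algebraic set $A\subset\rr^k$ there is a Lipschitz piecewise regular map on $C$ whose graph over $C\cap A$ is algebraic, and which agrees on $C\setminus A$ with a regular map on $\rr^k\setminus A$. The lemma is the case $A=\rr^k$. We use induction on $\dim A$, starting from the empty set. We may assume $C\cap A$ is Zariski dense in $A$. Then $A\setminus A'\subset C$ for an algebraic set $A'\subset A$ of smaller dimension.

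Let $h$ be the map provided for $A'$, and $D$ its graph over $C\cap A'$. Choose nonnegative polynomials $g$ and $a$ with zero sets $D$ and $A'$. The function $G(x)=g(x,h(x))$ is Lipschitz on $C$, vanishes on $C\cap A'$, and is regular off $A'$. By the \L ojasiewicz inequality, $G^r\lesssim a$ on $C$ for some $r$. So $w_0=G^r/a$ is bounded on $A\setminus A'$. By \eqref{eq:sphere} there are regular functions $w_i$ on $\rr^k\setminus A'$ with $\sum_{i\geq0}w_i^2=c$ on $A\setminus A'$.

Put $z_i=G^sw_i$ on $C\setminus A'$ and $z_i=0$ on $C\cap A'$. For $s$ large the $z_i$ are Lipschitz. To see this, note that $w_i$ and $\nabla w_i$ are bounded on bounded sets by a negative power of $a$. Let $x,x'\in C$ with $a(x)\geq a(x')$. If $|x-x'|$ is less than a small multiple of $a(x)$, apply the mean value theorem to $w_i$. Otherwise, use $|z_i|\lesssim a$.

Let $Y$ be the Zariski closure of the graph of $(h,z)$ over $A\setminus A'$. Where $a\neq0$ it coincides with this graph. It also satisfies the polynomial equations
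\[
az_0=g^{r+s},\qquad\textstyle\sum z_i^2=cg^{2s}.
\]
Where $a=0$ these force $g=0$ and $z=0$. So the graph of $(h,z)$ over $C\cap A$ is the algebraic set $Y\cup(D\times\{0\})$.
\end{proof}

\subsection{Lipschitz perturbations}\label{sub:perturb}

We record some standard facts. Manifolds are embedded in Euclidean spaces, and convergence is in the Lipschitz norm on compact sets.

If $f_j\to f$ and $g_j\to g$ with $g$ smooth, then $g_j\circ f_j\to g\circ f$. If maps $k_j:N\to N$ of a closed manifold converge to the identity, then they are bi-Lipschitz homeomorphisms for large $j$, and their inverses converge to the identity.

Let $Z$ be a compact submanifold without boundary. We say that subsets $Z_j$ \emph{converge} to $Z$ if they are the images of maps converging to the inclusion of $Z$. Equivalently, in a tubular neighborhood they are the graphs of sections of the normal bundle converging to zero. By the contraction principle, this holds if and only if $Z_j$ lies in arbitrarily small neighborhoods of $Z$ and is, locally near each point of $Z$, the zero set of maps converging to a submersion that defines $Z$. In particular, convergence is preserved by taking graphs, transverse intersections and transverse pullbacks.

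\subsection{A rational distance function}

\begin{prop}\label{prop:distance}
Let $\Sigma$ be a sphere of positive even dimension, and let $p:\rr^k\times\Sigma\to\rr^l$ be a polynomial map. Assume one component of $p$ is a coordinate $x_0$ of $\rr^k$. Put
\[
\delta(x)=\min_{z\in\Sigma}|p(x,z)|.
\]
Let $X\subset\rr^k$ be compact. Suppose that for each $x\in X$ the map $p(x,\cdot)$ has at most one zero, and is an immersion there. Then on a neighborhood of $X$ there is a Lipschitz function $\lambda\asymp\delta$ such that $\lambda^{2\kappa}$ is a rational function for some integer $\kappa\geq1$.
\end{prop}

\begin{proof}
Note that $\delta\geq|x_0|$, and that $\delta$ is Lipschitz on bounded sets.

\emph{Step 1: a power of $\delta$ is comparable to a rational function.} For $x\in X$, a zero of $|p(x,\cdot)|^2$ is a nondegenerate minimum. By compactness there are $t_0>0$ and a bounded neighborhood $U$ of $X$ with the following property. For $x\in U$ and $|t|<t_0$, the set
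\[
\{(z,v)\in\Sigma\times\rr:\ v^2=t-|p(x,z)|^2\}
\]
is empty if $t<\delta(x)^2$, and is a sphere of dimension $\dim\Sigma$ if $t>\delta(x)^2$. Its Euler characteristic is $0$ or $2$ accordingly.

The Euler characteristic of the fibers of a regular map of real algebraic sets is a finite sum of signs of polynomials on the target \cite{MP,PS}. Let $D(x,t)$ be the product of the nonzero polynomials in such a sum. Where $D\neq0$, its sign is determined by the sum modulo $4$. After changing the sign of $D$ if necessary,
\[
\sgn D(x,t)=\sgn(t-\delta(x)^2)
\]
whenever $x\in U$, $|t|<t_0$ and $D(x,t)\neq0$. The power of $t$ dividing $D$ is even, since $\delta>0$ generically. Dividing by it, we may assume $D(x,0)$ is not identically zero.

Fix a generic $x\in U$. The complex roots of $D(x,\cdot)$ of modulus less than $t_0$ fall into pairs of equal modulus, except for one root $\delta(x)^2$ if $\delta(x)^2<t_0$. Truncate the moduli of all roots at $t_0$. If their number is even, add one more entry $t_0$. Writing the list as $\tau_1\leq\cdots\leq\tau_s$, the pairs cancel in the alternating product, and
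\begin{equation}\label{eq:alternating}
\min(\delta^2,t_0)=\tau_1\tau_2^{-1}\tau_3\cdots\tau_{s-1}^{-1}\tau_s .
\end{equation}

Write $D=\sum_{i\leq d}D_i(x)t^i$, and let $\rho_1\leq\cdots\leq\rho_d$ be the untruncated moduli. The Newton polygon gives
\[
|D_d|\,\rho_{i+1}\cdots\rho_d\asymp
\max\Bigl(|D_i|,\ \max_{a<i<b}|D_a|^{\frac{b-i}{b-a}}|D_b|^{\frac{i-a}{b-a}}\Bigr),
\]
with constants depending only on $d$. For positive numbers, $\max(\alpha,\beta)\asymp\alpha+\beta$ and $\min(\alpha,\beta)\asymp\alpha\beta/(\alpha+\beta)$. So a fixed power of each $\tau_i$ is comparable to a rational function of $x$. By \eqref{eq:alternating} and continuity, there are nonzero polynomials $P,Q$ and an integer $m\geq1$ with
\[
|P|\asymp\delta^m|Q|\quad\text{on }U.
\]

\emph{Step 2: the gradient bound.} Let $L=2(\deg P)!$. Let $P_i(x)$ be the Euclidean norm of the $i$th derivative of $P$, so $P_i^2$ is a polynomial. Put
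\[
\|P\|_r=\Bigl(\sum_iP_i^Lr^{iL}\Bigr)^{1/L},
\]
and define $\|Q\|_r$ in the same way. This norm is comparable to the maximum of $|P|$ on the ball of radius $r$ about $x$, and also to its maximum on any smaller ball of comparable radius contained in it.

Fix $r_0>0$ and a neighborhood $U'$ of $X$ whose $r_0$-neighborhood lies in $U$. Let $x\in U'$ and $r\leq r_0$. On the ball of radius $r$ about $x$ we have $\delta\lesssim\delta(x)+r$. The opposite inequality holds on a smaller ball of comparable radius, because $\delta$ is Lipschitz and $\delta\geq|x_0|$. Hence
\begin{equation}\label{eq:scales}
\|P\|_r\asymp(\delta+r)^m\|Q\|_r .
\end{equation}

We work at generic points of $U'$, where all $P_i$ with $i\leq\deg P$ are positive. For $0\leq a<b\leq\deg P$ define
\[
r=\Bigl(\frac{P_a}{P_b}\Bigr)^{\frac1{b-a}},\qquad
\omega=\frac{P_ar^a}{\|P\|_r}=\frac{P_br^b}{\|P\|_r},\qquad
T_{ab}=\frac{\omega\,r^m\|Q\|_r^2}{\|P\|_r^2\,(1+r^L)^{c}},
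\]
where $c$ is a large integer. Then $0<\omega\leq1$, and $T_{ab}^L$ is a rational function of $x$. By \eqref{eq:scales},
\begin{equation}\label{eq:T}
T_{ab}\asymp\frac{\omega r^m}{(\delta+r)^{2m}}\ \text{ if }r\leq r_0,\qquad
T_{ab}\lesssim\omega\ \text{ if }r\geq r_0 .
\end{equation}
Put $A=1+\sum T_{ab}^L$. We claim that
\begin{equation}\label{eq:A}
A\asymp\delta^{-mL},\qquad|\nabla A|\lesssim\delta^{-mL-1}.
\end{equation}

The upper bound on $A$ follows from \eqref{eq:T}. For the lower bound, fix a large constant $K$. If $K\delta\geq r_0$, use $A\geq1$. Otherwise, suppose a single term $P_ir^i$ is the largest for all $r\in[\delta/K,K\delta]$. By \eqref{eq:scales}, $\|Q\|_r\asymp P_ir^i(\delta+r)^{-m}$ on this interval, with constants independent of $K$. For $K$ large this contradicts the Cauchy--Schwarz inequality
\[
\|Q\|_\delta^2\leq\|Q\|_{\delta/K}\|Q\|_{K\delta}.
\]
So at some $r$ in the interval two terms $a<b$ are both largest. For this pair $\omega\asymp1$ and $T_{ab}\asymp\delta^{-m}$.

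For the gradient, note that $|\nabla P_i|\lesssim P_{i+1}$. Hence
\[
|\nabla\log P_a|+|\nabla\log P_b|\lesssim1/(\omega r),
\]
and the same bound holds for $\nabla\log r$. At fixed $r$, the gradients of $\log\|P\|_r$ and $\log\|Q\|_r$ are $\lesssim1/r$. Their derivatives with respect to $\log r$ are bounded. Therefore $|\nabla T_{ab}^L|\lesssim T_{ab}^L/(\omega r)$, and \eqref{eq:T} gives the second half of \eqref{eq:A}.

By \eqref{eq:A}, the function $\lambda=A^{-1/mL}$ satisfies $\lambda\asymp\delta$ and has bounded gradient outside an algebraic hypersurface. On a segment in $U'$ not contained in this hypersurface, $1/A$ is a bounded rational function of one variable, so it has no jumps. Hence $\lambda$ extends to a locally Lipschitz function on $U'$. Shrink $U'$ and take $2\kappa=mL$.
\end{proof}

\subsection{Elimination}

Let $\phi:N\to C$ be a model with ring $\rc$, and let $y$ be the coordinates on $\rr^m$.

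\begin{prop}\label{prop:elimination}
Let $u,F\in\rc[y]$ and $q\in\rc[y]^m$, and let $K\subset\rr^m$ be a closed ball. Suppose that for each $x\in N$ the map $q(x,\cdot)$ has exactly one zero $\eta(x)$ in $K$, which is simple and lies in the interior of $K$. Suppose that the zero set $Z$ of $u$ is the graph of $\eta$ over a subset $W\subset N$, and that $F$ vanishes on $Z$. Then
\[
f(x)=F(x,\eta(x))
\]
is a limit, in the Lipschitz norm, of elements of $\rc$ vanishing on $W$.
\end{prop}

\begin{proof}
The zero $\eta$ is a smooth function of the coefficients of $q$, so its components lie in $\overline\rc$.

\emph{Step 1: the distance to $W$.} By Lemma \ref{lem:algebraic} we may append coordinates to $\phi$ so that $C$ is an algebraic set and the coefficients of $u,q,F$ are coordinates. Append also a coordinate $x_0$ which vanishes on $C$. Then $Z$ is a compact algebraic set.

By \eqref{eq:sphere} there are regular functions $w_i=P_i/Q_i$, with $Q_i$ nowhere zero, such that $(y,w)$ maps $Z$ to a sphere $\Sigma$. Adding zero functions, we may assume $\dim\Sigma$ is positive and even. Now regard the $w_i$ as variables, and put
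\[
p=(x_0,\ u,\ q,\ F,\ Q_iw_i-P_i).
\]
For $x\in C$, the map $p(x,\cdot)$ has a zero on $\Sigma$ exactly when $x\in W$. That zero is unique, and $p(x,\cdot)$ is an immersion there because $\eta(x)$ is a simple zero of $q(x,\cdot)$. So Proposition \ref{prop:distance} applies.

We have $|f|\lesssim\delta$ on $C$. Indeed, if $\delta(x)$ is small, then by compactness a minimizing point has $y$ close to $\eta(x)$. Hence $|y-\eta(x)|\lesssim|q(x,y)|$ and $|f(x)|\lesssim|F(x,y)|+|q(x,y)|$.

Using Lemma \ref{lem:hereditary}, we obtain a Lipschitz function $\lambda_0\geq0$ on $N$ such that
\[
\lambda_0^{2\kappa}\in\rc,\qquad\lambda_0^{-1}(0)=W,\qquad|f|\lesssim\lambda_0 .
\]
Put $\lambda=\Lambda\lambda_0$, where $\Lambda\geq1$ is a constant. The estimates below are uniform in $\Lambda$.

\emph{Step 2: a polynomial identity.} Write $q=H(y-\eta)$ and $F=f+h(y-\eta)$, where the matrix $H$ and the row vector $h$ have entries in $\overline\rc[y]$. The matrix $H(x,\eta(x))$ is the Jacobian of $q$, so its determinant $J$ is invertible in $\overline\rc$. With $e=J^{-1}\det H$ we have
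\begin{equation}\label{eq:identity}
fe=eF-J^{-1}h\operatorname{adj}(H)\,q,\qquad e(x,\eta(x))=1 .
\end{equation}
Let $S(x)$ be the linear map
\[
(a_0,\ldots,a_m)\mapsto a_0F+\textstyle\sum a_iq_i
\]
between spaces of polynomials in $y$ of bounded degree, in which the monomials are orthonormal. It is a matrix over $\rc$. If the degree bounds are large enough, \eqref{eq:identity} says that $fe=Sa$ for a vector $a$ over $\overline\rc$. Let $\mu$ be the vector over $\overline\rc$ representing evaluation at $\eta(x)$. Then
\[
\langle\mu,e\rangle=1,\qquad S^T\mu=f\omega
\]
for a Lipschitz vector $\omega$.

\emph{Step 3: regularization.} We apply to $S$ a filter of Tikhonov type. For a matrix $Y$ put
\[
\Theta(Y)=(1+(YY^T)^\kappa)^{-1},\qquad\Phi(Y)=Y^T\Theta(Y),\qquad\Psi(Y)=\Theta(Y)(YY^T)^{\kappa-1}Y .
\]
Up to transposition, $\Phi$ and $\Psi$ apply the odd functions $s/(1+s^{2\kappa})$ and $s^{2\kappa-1}/(1+s^{2\kappa})$ to the singular values. Each of these functions $\psi$ has $\psi$, $\psi'$ and $s\psi'$ bounded. A Lipschitz scalar function acts on symmetric matrices as a Lipschitz map for the Hilbert--Schmidt norm, and we apply this to $\left(\begin{smallmatrix}0&Y\\Y^T&0\end{smallmatrix}\right)$. It follows that
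\[
\lambda\Phi(S/\lambda)\quad\text{and}\quad\lambda\Psi(S/\lambda)
\]
are Lipschitz functions of the pair $(S,\lambda)$, of size $\lesssim\lambda$. We extend them by zero where $\lambda=0$.

The matrix $R=\lambda\Phi(S/\lambda)=S^T\Theta(S/\lambda)$ involves $\lambda$ only through $\lambda^{2\kappa}$. So its entries lie in $\rc$, and they vanish on $W$. Off $W$, writing $\Theta=\Theta(S/\lambda)$, we have
\[
\langle R\mu,a\rangle=\langle\Theta\mu,fe\rangle=f-f\langle(1-\Theta)\mu,e\rangle,
\qquad(1-\Theta)\mu=\frac f\lambda\,\Psi(S/\lambda)\,\omega .
\]
Therefore
\[
f-\langle R\mu,a\rangle=(f/\lambda)^2\,\langle\lambda\Psi(S/\lambda)\omega,e\rangle .
\]
Here $|f/\lambda|\lesssim1/\Lambda$ and $|\nabla(f/\lambda)|\lesssim1/\lambda$ almost everywhere off $W$. The last factor has size $\lesssim\lambda$ and gradient $\lesssim\Lambda$. So off $W$ the right hand side has size and gradient $\lesssim1/\Lambda$. The left hand side is continuous on $N$ and vanishes on $W$, so its Lipschitz norm is $\lesssim1/\Lambda$.

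Choose $\Lambda$ large, and then approximate $\mu$ and $a$ by vectors $\mu'$ and $a'$ over $\rc$. The function $\langle R\mu',a'\rangle$ lies in $\rc$, vanishes on $W$, and is as close to $f$ as we wish.
\end{proof}

\end{document}
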